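\documentclass[11pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{obs}[theorem]{Observation}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}

\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\II}{II}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Diff}{Diff}
\newcommand{\pRc}{\mathcal{R}^{\mathrm{pRc}}}
\newcommand{\psc}{\mathcal{R}^{\mathrm{psc}}}
\newcommand{\Sym}{\mathbf{Sym}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\eps}{\varepsilon}

\title{Sockets, symmetry, and the space of positive Ricci curvature metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

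\begin{abstract}
Burdick proved that the space of positive Ricci curvature metrics on a spin manifold of dimension $4n-1\ge7$ has infinitely many path components if the manifold admits a socket metric. We show that this hypothesis holds for every closed Ricci-positive manifold of dimension at least six with nonabelian continuous symmetry, and for every Ricci-positive product of such dimension. We also strengthen the conclusion. For a spin manifold of dimension $d\ge11$ with a socket metric, such as the sphere, we find elements of infinite order in the $j$-th homotopy group whenever $1\le j\le d-7$ and $d+j+1$ is divisible by four. When $d$ is odd, we find nonzero rational homology with no upper bound on $j$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main Results}

For a closed connected manifold $M^d$, let $\psc(M)$ be the space of metrics of positive scalar curvature (psc), and let $\pRc(M)$ be the subspace of metrics of positive Ricci curvature (pRc). Carr \cite{Carr} used the $\hat A$-genus to find infinitely many path components in $\psc(S^{4n-1})$ for $n\ge2$, and Wraith \cite{Wr} did the same for $\pRc(S^{4n-1})$. Burdick \cite[Theorem B]{Bu} extended Wraith's theorem to all spin manifolds of these dimensions that admit a \emph{socket metric} (Definition \ref{Socket}). His examples are assembled from spheres, projective spaces and lens spaces by sphere bundles and connected sums.

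We improve this theorem in both its hypothesis and its conclusion. The following class of manifolds is defined without any boundary condition.

\begin{definition}\label{Class}
Let $\Sym$ be the class of closed connected manifolds $M$ that satisfy at least one of the following.
\begin{enumerate}
\item $M$ has a pRc metric whose isometry group has nonabelian identity component.
\item $M$ fibers over a closed pRc manifold of dimension at least $3$. The fiber is a closed connected pRc manifold of dimension at least $2$, and the structure group acts on it by isometries.
\end{enumerate}
\end{definition}

In dimensions $d\ge6$ this class contains all compact homogeneous spaces with finite fundamental group and, by \cite{GZ}, all closed cohomogeneity one manifolds with finite fundamental group. It also contains every product of two closed pRc manifolds, whether or not they have any symmetry.

\begin{mainthm}\label{A}
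Let $M^d\in\Sym$ be spin.
\begin{enumerate}
\item If $d=4n-1\ge7$, then $\pRc(M)$ has infinitely many path components.
\item Let $d\ge11$ and $j\ge1$, with $d+j+1$ divisible by $4$. If $j\le d-7$, then $\pi_j(\pRc(M),g)$ has an element of infinite order for some $g$. If $d$ is odd, then $H_j(\pRc(M);\Q)\ne0$ with no upper bound on $j$.
\end{enumerate}
\end{mainthm}

The examples in \cite{Bu} have cyclic fundamental group. In Theorem \ref{A}(1) every finite group $\Gamma$ occurs, through the parallelizable manifolds $SU(2N)/\Gamma$. Theorem \ref{A} comes from the next two results. The first needs no spin structure.

\begin{mainthm}\label{B}
Every $M^d\in\Sym$ with $d\ge6$ admits a socket metric.
\end{mainthm}

\begin{mainthm}\label{C}
Let $M^d$, $d\ge11$, be a closed spin manifold that admits a socket metric. Let $j\ge1$, with $d+j+1$ divisible by $4$.
\begin{enumerate}
\item If $j\le d-7$, there is a map $S^j\to\pRc(M)$ that is nonzero in $H_j(\psc(M);\Q)$.
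\item If $d$ is odd, then $H_j(\pRc(M);\Q)\to H_j(\psc(M);\Q)$ is nonzero.
\end{enumerate}
\end{mainthm}

These are the degrees in which Botvinnik, Ebert and Randal-Williams \cite{BERW} found elements of infinite order for psc metrics. Much less has been known for pRc metrics. The classes of \cite{CSS} are torsion. The results of \cite{BEW,FR} require a connected summand that is a product of spheres, and in general they locate a class in one of several possible degrees. Frenck \cite[Theorem E]{Fr} finds elements of infinite order in a range of degrees, starting with $j=0$, for every simply connected pRc spin manifold with a nonzero rational Pontryagin class. He needs no further geometric hypothesis, but his method cannot apply when the Pontryagin classes vanish, as they do for spheres and Lie groups. To our knowledge Theorem \ref{C} is new even for $S^d$.

There is also a version for moduli spaces. Let $\Diff_{x_0}(M)$ be the group of diffeomorphisms that fix a point $x_0$ and its tangent space.

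\begin{mainthm}\label{D}
In Theorem \ref{C}(1), suppose that the rational Pontryagin classes of $M$ vanish. Then the map can be chosen to have infinite order in $\pi_j$ of the observer moduli space $\pRc(M)/\Diff_{x_0}(M)$.
\end{mainthm}

For odd-dimensional spheres, nonzero rational homotopy groups of this moduli space were found in \cite{BWW}. Those classes come from nontrivial bundles, so they do not lift to $\pRc(S^d)$.

The ideal statement would assume only that $M$ is spin and pRc, and would give homotopy classes for all $j$ with $d+j+1$ divisible by $4$. We do not prove this. In particular, we do not know whether every closed pRc manifold of dimension at least six admits a socket metric.

\subsection{Outline}

Section \ref{pscSection} contains the topology. We recall a bundle of Frenck and Reinhold with nonzero $\hat A$-genus and give it a fiberwise pRc metric away from one disk in the base. Section \ref{NeckSection} reviews gluing and constructs the necks that we use. In Section \ref{SocketSection} we show that $M$ admits a socket metric exactly when it can be collapsed along a pRc fiber, and we deduce Theorems \ref{A} and \ref{B} from the later results. Section \ref{SymSection} produces such a collapse from an $SU(2)$-action. In Section \ref{FamilySection} we insert families of metrics on $S^p\times S^q$ into a neck in $M$, which proves Theorem \ref{C}. Section \ref{Apps} contains the proof of Theorem \ref{D} and two corollaries.

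\section{The psc Picture}\label{pscSection}

\subsection{The work of Carr}

As in \cite{Carr}, we detect families of metrics by using that a closed psc spin manifold has vanishing $\hat A$-genus. Two standard facts produce the psc metrics. First, a path of psc metrics on a closed manifold $X$ gives a psc metric on $X\times[0,1]$ that is a product near the ends \cite{GL}. Second, suppose a bundle over a compact base has a connection and psc fiber metrics. By O'Neill's formulas, the submersion metric is psc once the base metric is multiplied by a large constant.

Let $L$ be closed and simply connected, and let $X_1,X_2$ be spin manifolds containing $L\times D^m$ in codimension zero. The \emph{fiber sum} $X_1\#_LX_2$ is formed by deleting the two copies of $L\times D^m$ and identifying the boundaries. It is spin, since $L\times D^m$ has only one spin structure. It is bordant to $X_1\sqcup X_2$, so for closed manifolds
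\begin{equation}\label{additive}
\hat A(X_1\#_LX_2)=\hat A(X_1)+\hat A(X_2).
\end{equation}

\subsection{The work of Frenck and Reinhold}

The bundle below and the computation of its $\hat A$-genus are essentially those of \cite[Section 2]{FR}. We include a proof because we need to know the bundle over the two axes of the base in order to put metrics on it. Twists of products of spheres are also used with pRc metrics in \cite{BNS}. The one deep input is that
\begin{equation}\label{disk}
\pi_i(B\Diff_\partial(D^{2m}))\text{ is finite for }2m\ge6\text{ and }1\le i\le2m-5;
\end{equation}
see \cite[Theorem 4.1]{RW} and \cite[Section 1]{KRW}.

\begin{prop}\label{Bundle}
Let $d\ge11$, $1\le j\le d-7$ and $d+j+1=4n$. There are $p,q\ge3$ with $p+q=d-1$, and a bundle $E\to B$ with fiber $L=S^p\times S^q$ over a closed connected $(j+2)$-manifold, such that:
\begin{enumerate}
\item $E$ is spin and $\hat A(E)\ne0$;
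\item over the complement of a disk in $B$ there is a fiberwise pRc metric, equal to $ds_p^2+ds_q^2$ on one fiber.
\end{enumerate}
\end{prop}

\begin{proof}
We have $n\ge4$ and $2n+2\le d-1\le4n-2$. Put $i=\lceil n/2\rceil$ and $i'=\lfloor n/2\rfloor$. We can then write $d-1=p+q$ with
\[
2i'+1\le p\le4i-1,\qquad 2i+1\le q\le4i'-1.
\]
Let $a=4i-1-p$ and $b=4i'-1-q$, so that $a+b=j$. Choose smooth maps
\[
\alpha:\R^a\times\R^p\to SO(2i+1)\subseteq SO(q),\qquad
\beta:\R^b\times\R^q\to SO(2i'+1)\subseteq SO(p),
\]
supported in the unit balls, that clutch vector bundles over $S^{4i}$ and $S^{4i'}$ with $p_i\ne0$ and $p_{i'}\neq0$. On $L=(\R^p\cup\infty)\times(\R^q\cup\infty)$ define
\[
\Phi_s(x,y)=(x,\alpha(s,x)y),\qquad \Psi_t(x,y)=(\beta(t,y)x,y).
\]
These lie in the group $\mathcal D$ of diffeomorphisms that fix $S^p\vee S^q$ and a neighborhood of $(\infty,\infty)$ pointwise. They define a $\mathcal D$-bundle over $S^{a+1}\vee S^{b+1}$. It extends over $B=S^{a+1}\times S^{b+1}$ if the Samelson product $(s,t)\mapsto[\Phi_s,\Psi_t]$ vanishes in $\pi_j(\mathcal D)$.

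Both $\Phi_s$ and $\Psi_t$ preserve $|x|$ and $|y|$, so their commutator is supported in $\{|x|,|y|\le1\}$. It moves only $2n+2$ of the coordinates. Regarding the others as parameters, we see that its class in $\pi_j\Diff_c(\R^{p+q})$ comes from
\[
\pi_{2n-4}\Diff_c(\R^{2n+2})=\pi_{2n-3}B\Diff_\partial(D^{2n+2}).
\]
By \eqref{disk} the class has finite order $N$. Now $[\Phi^N,\Psi]=\Phi[\Phi^{N-1},\Psi]\Phi^{-1}[\Phi,\Psi]$. Conjugation by $\Phi$ does not change a class in $\pi_j\Diff_c(\R^{p+q})$, since supports can be translated into $\{|x|>1\}$. So after replacing $\alpha$ by $\alpha^N$ the commutator is nullhomotopic, and we obtain $E\to B$.

Over $S^{a+1}$, the total space is a linear $S^q$-bundle over $S^{a+1}\times S^p$. Choose a linear connection that is trivial over the base point of $S^{a+1}$. Shrinking $S^q$ gives pRc metrics on all fibers $L$ \cite[9.70]{Besse}. At the base point the metric is a product of round spheres, and we deform it to $ds_p^2+ds_q^2$. We do the same over $S^{b+1}$. Since the complement of a disk in $B$ deformation retracts to the wedge, (2) follows.

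The section $(\infty,\infty)$ has trivial normal bundle and $L$ is $2$-connected, so $E$ is spin. Let $\bar s,\bar t$ be the generators of $H^*(B;\Q)$ from the two factors. Let $\bar x\in H^p(E;\Q)$ and $\bar y\in H^q(E;\Q)$ be dual to the subbundles $B\times S^q$ and $B\times S^p$. By Leray--Hirsch, a class that vanishes over both axes of $B$ is a multiple of $\bar s\bar t$. Hence the power sums $\sigma_m\in H^{4m}(E;\Q)$ of the Pontryagin roots satisfy
\[
\textstyle\sum_{m\ge1}\sigma_m\equiv c_1\bar s\bar x+c_2\bar t\bar y\pmod{\bar s\bar t},\qquad c_1c_2\neq0.
\]
A multiplicative class $\exp(\sum k_m\sigma_m)$ therefore evaluates on $E$ to $k_n\sigma_n[E]+c\,k_ik_{i'}$, where $c=\pm c_1c_2$. For $\hat A$ the coefficients are $a_m=-B_{2m}/(2m\,(2m)!)\ne0$, with $B_{2m}$ the Bernoulli numbers. For the signature they are $r_ma_m$, where $r_m=-2^{2m+1}(2^{2m-1}-1)<0$. The signature of $E$ vanishes by \cite{CHS}, as $\pi_1(B)$ acts trivially on $H^*(L)$. Eliminating $\sigma_n[E]$ gives
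\[
\hat A(E)=c\,a_ia_{i'}\,(1-r_ir_{i'}/r_n)\ne0.\qedhere
\]
\end{proof}

\section{The pRc Picture}

\subsection{The work of Perelman and Burdick}\label{NeckSection}

We sign the second fundamental form so that a Euclidean ball has $\II>0$.

\begin{theorem}[{\cite{Per}, \cite[Theorem A]{ReW}}]\label{Glue}
Suppose two pRc manifolds are joined along an isometry of compact boundary components with $\II_1+\II_2\ge0$. Then the union has a pRc metric that agrees with the given ones outside an arbitrarily small neighborhood of the join.
\end{theorem}

The following is \cite[Definitions 3.8 and 3.16]{Bu}, with a name added for the quantitative condition.

\begin{definition}\label{Socket}
Let $N$ be compact with connected boundary, and let $k$ be a metric on $\partial N$. The pair $(N,k)$ is \emph{$\nu$-convex} if $k$ extends to a pRc metric on $N$ with $\II>-\nu k$. It is \emph{almost weakly convex} if this holds for all $\nu>0$. A closed manifold $M^d$ \emph{admits a socket metric} if $(M\setminus D^d,ds^2_{d-1})$ is almost weakly convex.
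\end{definition}

\begin{obs}\label{Fill}
Let $(N,k)$ be almost weakly convex, and let $N'$ be a compact pRc manifold with boundary $(\partial N,k)$ and $\II\ge0$. Then $N\cup N'$ has a pRc metric that agrees with the metric of $N'$ outside an arbitrarily small neighborhood of $N$.
\end{obs}

Indeed, a small conformal change near $\partial N'$, with factor $1$ on the boundary, makes $\II>0$. Theorem \ref{Glue} then applies.

Necks that interpolate between boundary metrics go back to \cite{Per}; see also \cite{Bu2}. We need a quantitative version, in which we fix the volume form as Colding and Naber do in \cite{CN}.

\begin{lemma}\label{Neck}
Let $k_\sigma$, $\sigma\in[0,1]$, be a smooth path of metrics on a closed manifold $L^\ell$ that is constant near its ends. Suppose they all have the same volume form and $\Ric(k_\sigma)>(\ell-1)\lambda^2k_\sigma$. Let $0<x_0<x_1\le\lambda$. For $\tau\in[-T,0]$ put $\sigma=-\tau/T$ and $x=x_0+(x_1-x_0)\sigma$. If $T$ is large, then
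\[
G_\mu=e^{2\tau}\left(\frac{d\tau^2}{\mu^2x^2}+k_\sigma\right)
\]
is pRc for all $0<\mu\le1$. One $T$ serves for a compact smooth family of such paths. The principal curvatures of the boundary are $\mu x_0$ at $\tau=0$ and $-\mu x_1e^T$ at $\tau=-T$.
\end{lemma}

\begin{proof}
The unit normal of the slices is $\partial_t=\mu xe^{-\tau}\partial_\tau$. Their shape operator is $S=\mu xe^{-\tau}(I-K/T)$, where $K=\frac12k_\sigma^{-1}\partial_\sigma k_\sigma$ is trace-free. The normal, mixed and tangential parts of the Ricci tensor are
\[
-\partial_t\tr S-\tr S^2,\qquad \operatorname{div}S-d\tr S,\qquad \Ric_{\rm slice}-\partial_tS-(\tr S)S.
\]
So in an orthonormal frame
\[
e^{2\tau}\Ric=\begin{pmatrix}\mu^2\big(\ell x(x_1-x_0)/T-x^2|K|^2/T^2\big)&O(\mu/T)\\ O(\mu/T)&\Ric(k_\sigma)-(\ell-1)\mu^2x^2+O(1/T)\end{pmatrix}.
\]
For large $T$ the diagonal blocks are at least $c\mu^2/T$ and $c$, with $c>0$ independent of $\mu$ and $T$. The matrix is therefore positive definite for large $T$.
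\end{proof}

\begin{corollary}\label{Improve}
Let $(N^{\ell+1},k_0)$ be $\lambda$-convex. Let $k_\sigma$ be a path with $\Ric(k_\sigma)>(\ell-1)\lambda^2k_\sigma$ and $\vol k_\sigma\ge\vol k_0$. Then $(N,k_1)$ is $\nu$-convex for
\[
\nu=\lambda\,(\vol k_0/\vol k_1)^{1/\ell}.
\]
Moreover, almost weak convexity is preserved along every path of pRc boundary metrics.
\end{corollary}

\begin{proof}
Scale each $k_\sigma$ down to the volume of $k_0$. This preserves the Ricci bound. By Moser's theorem \cite{Mo}, pulling back by an isotopy makes the volume form constant, and the isotopy extends over $N$. Choose $0<x_0<x_1<\lambda$ with $\II\ge-x_0k_0$ on $\partial N$. Glue on $G_1$ along $\tau=0$, and rescale so that the new boundary is $k_1$. For the last statement, scale the path to constant volume and let $\lambda\to0$.
\end{proof}

\subsection{Sockets from collapse}\label{SocketSection}

Let $(F^r,h)$ be a closed connected pRc manifold, with $r\ge2$. For a metric $g_U$ and a positive function $\phi$ on a manifold $U$, write
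\[
\Ric^\phi=\Ric(g_U)-r\,\nabla^2\phi/\phi.
\]

\begin{definition}
We say that $M^d$ \emph{collapses along $F$} if there are an open ball $U$ of dimension $m=d-r\ge3$, a pair $(g_U,\phi)$ with $\Ric^\phi>0$, and an embedding $U\times F\subseteq M$, such that $g_U+\eps^2\phi^2h$ extends to a pRc metric on $M$ for all small $\eps>0$.
\end{definition}

An approximate warped product is enough for this.

\begin{lemma}\label{Adiabatic}
Consider an $F$-bundle over $(U,g_U)$ with a connection whose structure group preserves $h$. Let $h_\eps$ be fiber metrics converging smoothly to $\phi^2h$, and let $g_\eps=g_U\oplus\eps^2h_\eps$.
\begin{enumerate}
\item If $\Ric^\phi>0$, then $g_\eps$ is pRc over any given compact set for small $\eps$.
\item Suppose the bundle is an open subset of $M$ and $\dim U\ge3$. If the $g_\eps$ extend to metrics on $M$ with a uniform positive lower Ricci bound, then $M$ collapses along $F$.
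\end{enumerate}
\end{lemma}

\begin{proof}
By O'Neill's formulas \cite[9.36]{Besse}, in an adapted orthonormal frame and locally uniformly,
\begin{equation}\label{blocks}
\Ric(g_\eps)=\begin{pmatrix}\Ric^\phi+o(1)&o(\eps^{-1})\\ o(\eps^{-1})&\eps^{-2}(\phi^{-2}\Ric(h)+o(1))\end{pmatrix}.
\end{equation}
In the mixed block, the coefficient of $\eps^{-1}$ is $\operatorname{div}S-d\tr S$ for a shape operator $S$ of the fiber. It tends to zero because $S$ tends to a constant multiple of the identity on each fiber. This proves (1).

In (2), formula \eqref{blocks} forces $\Ric^\phi>0$. In a local trivialization, use a cutoff function to make the connection trivial and $h_\eps=\phi^2h$ over a small ball. By (1) the new metrics are still pRc.
\end{proof}

Theorem \ref{B} rests on two propositions.

\begin{prop}\label{Equiv}
Let $d\ge6$. If $M^d$ collapses along some $F$, then it admits a socket metric. If $M^d$ admits a socket metric, then it collapses along $S^q$ for every $2\le q\le d-3$.
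\end{prop}

\begin{prop}\label{SU2}
If $SU(2)$ acts nontrivially and isometrically on a closed connected pRc manifold $M^d$ with $d\ge6$, then $M$ collapses along a principal orbit.
\end{prop}

\begin{proof}[Proof of Theorems \ref{A} and \ref{B}]
In case (1) of Definition \ref{Class} there is a nontrivial homomorphism from $SU(2)$ to the isometry group, so $M$ collapses by Proposition \ref{SU2}. In case (2) it collapses by \eqref{blocks} and Lemma \ref{Adiabatic}, with $\phi=1$. Proposition \ref{Equiv} now gives Theorem \ref{B}.

By \cite[Theorem B]{Bu}, $\pRc(M)$ has infinitely many path components whenever $M$ is a spin manifold of dimension $4n-1\ge7$ with a socket metric. This gives Theorem \ref{A}(1). Part (2) follows from Theorems \ref{B} and \ref{C}.
\end{proof}

We begin the proof of Proposition \ref{Equiv} with a lemma. It uses a small warped fiber to sharpen a cone in the base. This idea goes back to Sha and Yang \cite{SY}; compare \cite{HNW,RT,Zh}.

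\begin{lemma}\label{Thin}
If $M$ collapses along $F$, then $(M\setminus(D^m\times F),\,ds^2_{m-1}+h)$ is almost weakly convex.
\end{lemma}

\begin{proof}
By Lemma \ref{Adiabatic}(1), we may change $(g_U,\phi)$ on a compact set as long as $\Ric^\phi$ stays positive. Fix $o\in U$ and let $s$ be the distance from $o$.

\emph{Step 1: we arrange $d\phi(o)=0$.} Replace $(g_U,\phi)$ by $(e^{2\psi}g_U,e^{-(m-2)\psi/r}\phi)$. The two Hessians of $\psi$ that arise cancel, so $\Ric^\phi$ changes by $-(\Delta\psi)g_U+O(|d\psi|+|d\psi|^2)$. Take $\psi=-\beta\chi\log\varrho$, where $\varrho^2=s^2+\sigma^2$ and $\chi$ is a fixed cutoff with small support that equals $1$ near $o$. Where $\chi=1$ we have $|d\psi|\le\beta/\varrho$ and, since $m\ge3$, also $-\Delta\psi\ge\beta/(2\varrho^2)$. Elsewhere $\psi$ is $O(\beta)$ in $C^2$. So for a small $\beta>0$ independent of $\sigma$, the new tensor is positive, and it is at least $\beta g_U/(4\varrho^2)$ near $o$.

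Now subtract from $\log\phi$ its linear part at $o$, cut off to the ball $s\le\sigma$. This changes the tensor by $O(1/\sigma)$ on a set where it is at least $\beta/(8\sigma^2)$. It therefore stays positive for small $\sigma$.

\emph{Step 2: we make $g_U$ round and $\phi$ constant near $o$.} In normal coordinates, our pair has the same $1$-jet at $o$ as the metric of curvature $1$ with the constant function $\phi(o)$. Interpolate between the two pairs with a logarithmic cutoff $\chi(s)$, for which both the support and $|s\chi'|+|s^2\chi''|$ are small. The tensor $\Ric^\phi$ is affine in the second derivatives of the pair. So the result is uniformly close to convex combinations of the two positive tensors at $o$, and is positive.

\emph{Step 3.} Put $p=m-1\ge2$. Remove a small round ball of radius $s_0$ about $o$, times $F$, and rescale so that $S^p$ has radius $1$ on the boundary. After renaming $\eps$, the boundary is $ds_p^2+\eps^2h$. Its principal curvatures are $-c$ and $0$, where $c=\cos s_0<1$. We attach
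\[
\frac{da^2}{x^2}+a^2ds_p^2+\eps^2a^{2\alpha}h,\qquad x=ca^\gamma,\quad a\in[a_0,1].
\]
With $\phi=a^\alpha$, the radial and spherical eigenvalues of $a^2\Ric^\phi$ are
\[
\big(r\alpha(1-\alpha)-(p+r\alpha)\gamma\big)x^2\quad\text{and}\quad(p-1)(1-x^2)-(\gamma+r\alpha)x^2.
\]
Both are positive if $0<\gamma\ll\alpha\ll1$. So for each $a_0>0$ the attached piece is pRc for small $\eps$. Its principal curvatures at $a=1$ are $c$ and $\alpha c$, so Theorem \ref{Glue} applies.

Choose $\lambda>0$ such that $ds_p^2+t^2h$ has $\Ric>(d-2)\lambda^2$ for all $0<t\le1$. Fix $a_0$ with $ca_0^\gamma<\lambda$. After rescaling by $1/a_0$, we see that $(M\setminus(D^m\times F),ds_p^2+t^2h)$ is $\lambda$-convex for all small $t$. Apply Corollary \ref{Improve} to the path that increases $t$ to $1$. It gives $\nu=\lambda t^{r/(d-1)}$, which tends to zero with $t$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Equiv}]
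Suppose that $M$ collapses along $F^r$, and let $p=d-1-r\ge2$. We first replace $F$ by a sphere. For small $\eps$, give $D^{p+1}$ a positively curved metric $dt^2+f(t)^2ds_p^2$, $t\in[0,1]$, with $f=\eps\sqrt t$ on $[\frac12,1]$. By Lemma \ref{Thin}, Corollary \ref{Improve} and Observation \ref{Fill}, we can glue the product $D^{p+1}\times F$ back into $M$. This shows that $M$ collapses along $S^p$, with $U$ a ball in $(\frac12,\frac34)\times F$ and $\phi=\sqrt t$. Repeating the argument shows that $M$ also collapses along $S^r$.

Since $d\ge6$, one of $p,r$ is at least $3$. By Lemma \ref{Thin} there is therefore an embedded $S^{e_1+1}\times D^{e_2+1}$, with $e_1,e_2\ge2$ and $e_1+e_2=d-2$, whose complement is almost weakly convex for the product of round metrics.

Fix $\gamma\in(0,1)$ and $\lambda>1$ with $(1-\gamma)(d-\frac32)>(d-2)\lambda^2$. For $\eta>0$ and $0\le x\le1.1$ put
\[
\psi(z)=z(1+z^2/\eta^2)^{-\gamma/2},\qquad z_i(x)=\sqrt{e_i}\sin(x/\sqrt{e_i}),\qquad F_i=\psi\circ z_i.
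\]
The function $\psi$ is concave and satisfies $1-\gamma\le z\psi'/\psi\le1$. Give $S^{e_1+1}\times D^{e_2+1}$ the metric
\[
\big(dx^2+F_1(x)^2ds_{e_1}^2\big)+\big(dy^2+F_2(y)^2ds_{e_2}^2\big),\qquad y\le1.1,
\]
where $F_1$ is extended concavely so that the first factor closes up to a positively curved sphere. This metric is pRc and has $\II\ge0$. Its boundary is joined through pRc metrics to a product of round spheres, by linear interpolation of concave warping functions. So it too can be glued back into $M$.

Now remove the disk $x^2+y^2<1$. The principal curvatures of this disk are $1$, $xF_1'/F_1$ and $yF_2'/F_2$, all at most $1$. Thus $(M\setminus D^d,k_\eta)$ is $\lambda$-convex, where
\[
k_\eta=d\theta^2+f_1^2ds_{e_1}^2+f_2^2ds_{e_2}^2,\qquad f_1=F_1(\cos\theta),\quad f_2=F_2(\sin\theta).
\]
With $x=\cos\theta$, the properties of $\psi$ and the inequality $t\cot t\ge1-t^2/2$ give
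\[
-\frac{f_1''}{f_1}=\frac{xF_1'-(1-x^2)F_1''}{F_1}\ge(1-\gamma)\frac{xz_1'-(1-x^2)z_1''}{z_1}\ge(1-\gamma)\Big(1+\frac{1-\frac32x^2}{e_1}\Big).
\]
The same holds for $f_2$ with $y=\sin\theta$. As $x^2+y^2=1$, we get
\[
\Ric(\partial_\theta,\partial_\theta)=-e_1f_1''/f_1-e_2f_2''/f_2\ge(1-\gamma)(d-\tfrac32).
\]
The $f_i$ are concave, $f_1'f_2'\le0$, and $|f_i'|\le\psi(z_i)/z_i$ with $z_i\le1$. So the Ricci curvature tangent to $S^{e_i}$ is at least
\[
\frac{1-f_i'^2}{f_i^2}\ge\frac{(1+z_i^2/\eta^2)^\gamma-1}{z_i^2}\ge(1+\eta^{-2})^\gamma-1.
\]
Hence there is an $\eta_0$ such that $\Ric(k_\eta)>(d-2)\lambda^2$ for all $\eta\le\eta_0$. The volume of $k_\eta$ increases with $\eta$ and tends to zero as $\eta\to0$.

Linear interpolation of $(f_1,f_2)$ with $(\cos,\sin)$ joins $k_{\eta_0}$ to the round metric through positively curved metrics. By first shrinking $k_{\eta_0}$, we obtain a fixed path from $k_{\eta_0}$ to a small round metric along which $\Ric>(d-2)\lambda^2$. Precede it by the path from $k_\eta$ to $k_{\eta_0}$, apply Corollary \ref{Improve}, and let $\eta\to0$. This shows that $M$ admits a socket metric.

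For the converse, which is close to \cite[Lemma 3.19]{Bu}, let $p=d-1-q\ge2$. Give $S^d$ the metric
\[
dt^2+\cos^2t\,ds_p^2+f(t)^2ds_q^2,\qquad t\in[0,\pi/2].
\]
Here $f$ is concave, odd at $0$ with $f'(0)=1$ and $f'''(0)<0$, and equal to $\eps$ on $[\pi/4,\pi/2]$. This metric is pRc. Cutting $S^p$ in half gives a disk with totally geodesic boundary $dt^2+\cos^2t\,ds_{p-1}^2+f^2ds_q^2$. Linear interpolation of $f$ with $\sin$ joins this boundary to the round metric through pRc metrics. By Corollary \ref{Improve} and Observation \ref{Fill}, the disk can be glued into any manifold with a socket metric. Its interior contains the product of $\eps^2ds_q^2$ with a fixed ball in the unit $(p+1)$-sphere.
\end{proof}

\subsection{Collapse from symmetry}\label{SymSection}

We now prove Proposition \ref{SU2}. Searle and Wilhelm \cite{SW} combine a Cheeger deformation \cite{Ch} with a conformal change near the singular orbits, and we borrow both tools. They assume that the quotient is pRc, which we cannot do. Instead we let the Cheeger parameter vary with the volume of the orbit.

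Give $G=SU(2)$ the bi-invariant metric $g_G$ of curvature $1$, and suppose $\Ric(g)\ge\kappa>0$ on $M$. Let $\Xi:\mathfrak g\to TM$ send $a$ to its Killing field $\xi_a$. Let $P=\Xi^*\Xi$, with eigenvalues $\lambda_1\le\lambda_2\le\lambda_3$. An orthonormal eigenbasis satisfies $[a_1,a_2]=\pm2a_3$, and the $\nabla\xi_a$ are bounded. Hence
\begin{equation}\label{eigen}
\lambda_3\le C\lambda_2.
\end{equation}
In this subsection $c,C,C_0$ are positive constants that depend only on $g$ and the action.

Let $r\in\{2,3\}$ be the dimension of the principal orbits, and let $\mathcal S$ be the union of the orbits of smaller dimension. If $r=2$, then $\lambda_1=0$ and $\lambda_2=\lambda_3$, because $P$ is invariant under an isotropy circle.

\begin{lemma}\label{Conformal}
For all $K,\zeta>0$ there are an open neighborhood $V$ of $\mathcal S$ and an invariant function $w$ with $|dw|\le\zeta$ and $\nabla^2w\le\zeta g$ that have the following property. At each point of $V$, some unit vector $Y$ orthogonal to the orbit has $\nabla^2w(Y,Y)\le-K$.
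\end{lemma}

\begin{proof}
Let $X$ be an invariant submanifold of positive codimension, and let $\chi:X\to[0,1]$ be invariant with compact support. Extend $\chi$ to be constant along short normal geodesics, and let $\rho$ be arclength along them. For any $\zeta'>0$ there is an even function $f$ with arbitrarily small support such that
\[
|f|,|f'|\le\zeta',\qquad f''\le\zeta',\qquad f'\le0\text{ on }[0,\infty),\qquad f''(0)=-K-1-\zeta.
\]
To find it, let $f'$ drop quickly to a tiny negative value and return slowly to zero. Since $\nabla^2\rho$ is bounded below, the function $\chi f(\rho)$ has gradient and Hessian at most $\zeta/2$ when $\zeta'$ is small. Near the set $\{\chi=1\}\subseteq X$, its Hessian in the direction of a normal geodesic is less than $-K-\zeta$. These directions are orthogonal to the orbits.

Apply this first to the fixed point set with $\chi=1$, obtaining a neighborhood $V_0$. The compact set $\mathcal S\setminus V_0$ is empty if $r=2$. If $r=3$ it lies in the union of the two-dimensional orbits, which is a submanifold by the slice theorem. Apply the construction to this submanifold with $\chi=1$ near $\mathcal S\setminus V_0$, and add the two functions.
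\end{proof}

\begin{proof}[Proof of Proposition \ref{SU2}]
\emph{Step 1: the parameter.} For $t>0$ define $W(t,x)$ by
\[
W^rt^{3-r}=\det(t^2+P_x)^{1/2}.
\]
Fix $\delta\in(0,1)$ and let $\eps>0$ be small. As $t$ increases, $(W+\delta)/t$ decreases from $\infty$ to $1$ with negative derivative. So the equations
\[
l=\eps(u+\delta),\qquad u(x)=W(l(x),x)
\]
define smooth invariant functions $l$ and $u$, and $\eps\delta\le l\le C\eps$.

Put $s=(t^2+\lambda_1)^{1/2}$ if $r=3$, and $s=W$ if $r=2$. For $t\le1$, the derivatives in $(t,x)$ satisfy
\[
|DW|\le CW/s,\qquad|D^2W|\le CW/s^2,\qquad W\le Cs^{1/3}.
\]
For $r=3$ this holds because $W^6=\det J^*J$, where $J=(\Xi,t):\mathfrak g\to TM\oplus\mathfrak g$ has bounded derivatives and least singular value $s$. For $r=2$ it holds because $W^2=t^2+|\Xi|^2/2$.

Now set $t=l$. Since $s\ge l\ge\eps\delta$, we have $\eps u/s\le C\eps^{1/3}\delta^{-2/3}$. In particular $0\le\eps\partial_tW\le\frac12$ for small $\eps$. Implicit differentiation gives $|\nabla l|\le C\eps u/s$ and $|\nabla^2l|\le C\eps u/s^2$. Therefore
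\begin{equation}\label{omega}
\omega:=|\nabla l|^2+l|\nabla^2l|\le C\eps u/s\le C\eps^{1/3}\delta^{-2/3}.
\end{equation}

Let $g_l$ be the quotient metric on $M=(M\times G)/G$ induced by the warped product $g+l^2g_G$ and the diagonal action. We use tildes for the warped product, and we identify its tangent space at $(x,1)$ isometrically with $T_xM\oplus\mathfrak g$. The vertical vectors are then $\tilde\xi_a=(\xi_a,la)$. The horizontal projection of $(0,\eta)$ is
\begin{equation}\label{proj}
(-\xi_b,Q\eta),\qquad\text{where } b=l(l^2+P)^{-1}\eta,\quad Q=P(l^2+P)^{-1}.
\end{equation}
Its vertical projection is $\tilde\xi_b$, so $|\tilde\xi_b|\le|\eta|$. Put $q=\tr Q$.

Fix a unit horizontal vector $Z=(Y,\eta)$ and a horizontal orthonormal basis $Z_i=(Y_i,\eta_i)$. Then $|\eta|^2\le\sum|\eta_i|^2=q$. For an invariant function $f$ on $M$, the Hessian with respect to $g_l$ is
\begin{equation}\label{hess}
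\nabla^2_lf(Z,Z)=\tilde\nabla^2f(Z,Z)=\nabla^2f(Y,Y)+|\eta|^2\langle\nabla l,\nabla f\rangle/l.
\end{equation}
Let $H=\nabla^2u(Y,Y)$. We prove two lower bounds for $\Ric_l(Z,Z)$ in which $H$ appears with opposite signs.

\emph{Step 2: the first bound.} The curvature of the warped product is
\begin{align*}
\tilde R(Z,Z_i,Z_i,Z)={}&R(Y,Y_i,Y_i,Y)+\frac{1-|\nabla l|^2}{l^2}|\eta\wedge\eta_i|^2\\
&-\frac1l\Big(|\eta_i|^2\nabla^2l(Y,Y)+|\eta|^2\nabla^2l(Y_i,Y_i)-2\langle\eta,\eta_i\rangle\nabla^2l(Y,Y_i)\Big).
\end{align*}
By O'Neill's formula, $\Ric_l(Z,Z)$ is the sum of these terms plus $3|A_Z|^2$, where $|A_Z|^2=\sum|A_ZZ_i|^2$. By \eqref{eigen},
\[
\textstyle\sum|\eta\wedge\eta_i|^2=q|\eta|^2-\langle Q\eta,\eta\rangle\ge cq|\eta|^2.
\]
By \eqref{proj}, the last terms sum to $-2\nabla^2l(Y,\xi_b)/l$. The field $\nabla l$ is horizontal, so
\[
\langle A_Z\nabla l,\tilde\xi_b\rangle=\tilde\nabla^2l(Z,\tilde\xi_b)=\nabla^2l(Y,\xi_b)+|\nabla l|^2\langle\eta,lb\rangle/l.
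\]
It follows that $2|\nabla^2l(Y,\xi_b)|/l\le|A_Z|^2+3|\nabla l|^2|\eta|^2/l^2$. Altogether,
\[
\Ric_l(Z,Z)\ge-C_0-\frac{qH}{u+\delta}+(cq-C\omega)\frac{|\eta|^2}{l^2}.
\]
Where $q\ge\frac12$, the last term is nonnegative for small $\eps$, by \eqref{omega}. Where $q<\frac12$, we have $\lambda_3\le l^2$, so $u\le\sqrt2\,l\le\sqrt2\,s$ and $\omega\le C\eps$. Since $|\eta|^2\le q$, the last term is then at least $-C\omega^2/l^2\ge-C/\delta^2$. Thus
\begin{equation}\label{first}
\Ric_l(Z,Z)\ge-\Lambda-\frac{qH}{u+\delta},\qquad
\Lambda=\begin{cases}C_0&q\ge\frac12,\\ C_0+C/\delta^2&q<\frac12.\end{cases}
\end{equation}

\emph{Step 3: the second bound.} The orbits in $M\times G$ have volume proportional to $v=u^rl^{3-r}$. Let $S_Z$ be their shape operator in the direction $Z$, so that $\tr S_Z=Z\log v$. By \cite[9.36]{Besse},
\[
\Ric_l(Z,Z)=\widetilde\Ric(Z,Z)+2|A_Z|^2+|S_Z|^2+\tilde\nabla^2\log v(Z,Z).
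\]
We have $|S_Z|^2\ge r(Z\log u)^2+(3-r)(Z\log l)^2$. For $r=3$ this is the Cauchy--Schwarz inequality. For $r=2$, the diagonal entry of $S_Z$ in the direction $\ker P$ is $Z\log l$, and we apply Cauchy--Schwarz to the other two. Using \eqref{hess} and $\nabla l=\eps\nabla u$, we get
\[
|S_Z|^2+\tilde\nabla^2\log v(Z,Z)\ge\frac{rH}u+\frac{(3-r)H}{u+\delta}.
\]
Moreover,
\[
\widetilde\Ric(Z,Z)=\Ric(Y,Y)-\frac{3H}{u+\delta}+(2-l\Delta l-2|\nabla l|^2)\frac{|\eta|^2}{l^2}.
\]
So by \eqref{omega}, for small $\eps$,
\begin{equation}\label{second}
\Ric_l(Z,Z)\ge\kappa+\frac{r\delta H}{u(u+\delta)}.
\end{equation}
Multiply \eqref{first} by $r\delta$, multiply \eqref{second} by $qu$, and add. The terms in $H$ cancel, leaving
\begin{equation}\label{combined}
\Ric_l\ge\frac{qu\kappa-r\delta\Lambda}{qu+r\delta}.
\end{equation}

\emph{Step 4: the conformal change.} Let $w$ be invariant, with $|dw|\le2\zeta\le1$ and $\nabla^2w\le2\zeta g$. Since $\nabla w$ commutes with $\xi_a$, the derivative of $|\xi_a|^2$ along $\nabla w$ is $2\nabla^2w(\xi_a,\xi_a)\le4\zeta|\xi_a|^2$. Hence $\langle\nabla w,\nabla_x\log W\rangle\le2\zeta$. As $\nabla l=\eps\nabla_xW/(1-\eps\partial_tW)$, we get $\langle\nabla l,\nabla w\rangle/l\le4\zeta$. By \eqref{hess}, $\nabla_l^2w\le4\zeta g_l$. So on $g_l$-unit vectors
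\[
\Ric(e^{2w}g_l)\ge\Ric_l-\Delta_lw-C\zeta.
\]
Here $-\Delta_lw\ge-C\zeta$ everywhere. If $Y$ is a unit vector orthogonal to the orbit, then $(Y,0)$ is horizontal, and so $-\Delta_lw\ge-\nabla^2w(Y,Y)-C\zeta$.

On compact subsets of $M\setminus\mathcal S$ we have $q\to r$ and $u\to u_0$ as $\eps\to0$, where $u_0>0$ does not depend on $\delta$. We make our choices in the following order.
\begin{enumerate}
\item Fix $\zeta$ so that the errors of size $C\zeta$ total less than $\kappa/4$.
\item Take $(w_1,V_1)$ from Lemma \ref{Conformal} with $K=C_0+\kappa$.
\item Fix $\delta$ so that $(u_0\kappa-\delta C_0)/(u_0+\delta)>\kappa/2$ outside $V_1$.
\item Take $(w_2,V_2)$ from Lemma \ref{Conformal} with $K=C_0+C/\delta^2+\kappa$.
\end{enumerate}
For small $\eps$, inequality \eqref{combined} gives $\Ric_l\ge\kappa/2$ outside $V_1$. It also gives $\Ric_l\ge-C_0$ outside $V_2$, and $\Ric_l\ge-C_0-C/\delta^2$ everywhere. With $w=w_1+w_2$ we conclude that $\Ric(e^{2w}g_l)\ge\frac\kappa4g_l$ on all of $M$.

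Near a principal orbit $F$, the metrics $e^{2w}g_l$ are submersion metrics. Their base has dimension $d-r\ge3$, and neither the base metric nor the horizontal distribution depends on $\eps$. On the orbits, $g_l(\xi_a,\xi_a)=l^2\langle Qa,a\rangle$. So the fiber metrics divided by $\eps^2$ converge smoothly to $\phi^2h$. Here $\phi=e^w(u_0+\delta)$, and $h$ is the normal homogeneous metric on $F$, which has positive curvature. Parallel transport is $G$-equivariant, so it preserves $h$. Lemma \ref{Adiabatic}(2) completes the proof.
\end{proof}

\subsection{Families of necks}\label{FamilySection}

A loop of pRc metrics on the cross section of a neck gives a single pRc metric on $M$. We apply this to the family of loops that comes from Proposition \ref{Bundle}.

\begin{lemma}\label{Transfer}
Let $M^d$ admit a socket metric, let $j$, $L$ and $E\to B$ be as in Proposition \ref{Bundle}, and let $N\ge1$. There is a smooth map $(S^j)^N\to\pRc(M)$ whose restriction $b\mapsto g_b$ to each of the $N$ coordinate spheres has the following property. For all large $R$, the metric $g_b+R^2ds_j^2$ on $M\times S^j$ extends to a psc metric on
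\[
Z=(M\times D^{j+1})\#_LE
\]
that is a product near the boundary.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{C}]
For (1), let $g:S^j\to\pRc(M)$ be any of the coordinate spheres in Lemma \ref{Transfer}. Suppose that it vanishes in $H_j(\psc(M);\Q)$. Rational homology agrees with rational framed bordism. So some number $m\ge1$ of copies of $g$ bounds a map $\Sigma^{j+1}\to\psc(M)$, where $\Sigma$ is a closed stably framed manifold $\hat\Sigma$ with $m$ disks removed. We may take this map to be smooth and constant in the collar direction.

After enlarging the base we get a psc metric on $M\times\Sigma$, and we cap it off with $m$ copies of $Z$. The result is a closed psc spin manifold, namely the fiber sum of $M\times\hat\Sigma$ with $m$ copies of $E$. By \eqref{additive} its $\hat A$-genus is $\pm m\hat A(E)\ne0$. This is a contradiction.

For (2), let $j_0=4$ if $d\equiv3\pmod4$, and let $j_0=2$ if $d\equiv1\pmod4$. Then (1) applies to $j_0$, and $j=Nj_0$ for some $N$. Consider the map $(S^{j_0})^N\to\pRc(M)$ of Lemma \ref{Transfer}. By the argument above, each coordinate sphere is nonzero in $H_{j_0}(\psc(M);\Q)$. So some $c\in H^{j_0}(\psc(M);\Q)$ is nonzero on all of them. It pulls back to $\sum c_i\sigma_i$, where the $\sigma_i$ are the generators and all $c_i\ne0$. As $j_0$ is even, $c^N$ evaluates on $(S^{j_0})^N$ to $N!\,c_1\cdots c_N\ne0$.
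\end{proof}

\begin{proof}[Proof of Lemma \ref{Transfer}]
Let $k=ds_p^2+ds_q^2$. By Proposition \ref{Equiv} and Lemma \ref{Thin}, we have $M=M_+\cup_LM_-$, where $(M_+,k)$ is almost weakly convex and $M_-=D^{p+1}\times S^q$. A small perturbation of the product of a hemisphere and a sphere gives $M_-$ a pRc metric with boundary $k$ and $\II>0$.

First let $N=1$. Put $\Omega=D^{j+1}\times[0,1]$. Let $E'\to\Omega\#B$ be the fiber sum of $L\times\Omega$ and $E$, formed in the interior. Apart from its corners, $\Omega\#B$ is $B$ with a disk removed. So $E'$ has a fiberwise pRc metric. Over $\partial\Omega$ this metric is a map to $\pRc(L)$, and we choose the identification of fibers in the sum so that it lands in the component of $k$.

We now adjust this map by homotopies, which extend to the fiberwise metric through a collar. Fix a base point $b_0\in S^j$. We first make the map equal to $k$ near the contractible set
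\[
(D^{j+1}\times\{0,1\})\cup(\{b_0\}\times[0,1]).
\]
Next we rescale and apply Moser's theorem with parameters, so that all its values have the volume form of $k$. This does not move the values already equal to $k$. On $S^j\times[0,1]$ we now have a smooth family of loops $k_{b,\sigma}$ based at $k$. We take the fiberwise metric to be independent of the radial coordinate of $D^{j+1}$ near $S^j\times[0,1]$.

Apply Lemma \ref{Neck} to these loops, fixing $x_0$, $x_1$ and $T$. For small $\mu$, we can glue a rescaled copy of $M_-$ to the end $\tau=-T$. To the end $\tau=0$ we glue $M_+$, with a metric satisfying $\II>-\mu x_0k$. Near its ends the neck does not depend on $b$, so we use the same smoothing for all $b$. This gives a family $g_b\in\pRc(M)$ for each small $\mu$.

To choose $\mu$, regard $Z$ as $M\times D^{j+1}$ with the part $L\times\Omega$ over the neck replaced by $E'$. Let $g_D$ be a metric on $D^{j+1}$ of nonnegative scalar curvature that is a product with $ds_j^2$ near the boundary. Fix the following data, none of which depends on $\mu$:
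\begin{itemize}
\item a metric $g'$ on $\Omega\#B$ equal to $e^{2\tau}x^{-2}d\tau^2+g_D$ near $\partial\Omega$;
\item a connection on $E'$ that is trivial near $\partial\Omega$;
\item the fiberwise metric above, multiplied by a positive function on the base that equals $e^{2\tau}$ near $\partial\Omega$.
\end{itemize}
For small $\mu$, the resulting submersion metric over $\mu^{-2}g'$ is psc. Near $D^{j+1}\times\{0,1\}$ it is the product of the neck metric with $\mu^{-2}g_D$, and we carry out the smoothing inside this product region. It therefore fits together with the psc metric $g_{b_0}+\mu^{-2}g_D$ on the rest of $Z$. We obtain a psc metric on $Z$ that is a product near the boundary, with boundary metric $g_b+\mu^{-2}ds_j^2$.

The scalar curvature of $g_b+R^2ds_j^2$ has the form $\operatorname{scal}(g_b)+R^{-2}\Theta$, with $\Theta$ independent of $R$. It is positive at $R=1/\mu$ and at $R=\infty$, hence for all $R\ge1/\mu$. Attaching a psc cylinder gives the required extension for each such $R$.

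For general $N$, assign to $(b_1,\dots,b_N)$ the concatenation of the loops $k_{b_1,\sigma},\dots,k_{b_N,\sigma}$, and build the necks as before. On each coordinate sphere this is the original family of loops, reparametrized. So it also extends to a fiberwise pRc metric on $E'$. It remains only to take $\mu$ small enough for all $N$ of these extensions.
\end{proof}

\section{Further Consequences}\label{Apps}

\subsection{Moduli spaces}

\begin{proof}[Proof of Theorem \ref{D}]
Let $g:S^j\to\pRc(M)$ be given by Lemma \ref{Transfer}. The projection to the observer moduli space is a principal $\Diff_{x_0}(M)$-bundle (see \cite{BWW}). So if $m[g]$ vanishes there for some $m\ge1$, then $m[g]$ is the orbit of $g_{b_0}$ under a class in $\pi_j\Diff_{x_0}(M)$.

This class clutches an $M$-bundle $X\to S^{j+1}$. The total space is spin, because the clutching family is based at the identity and fixes a frame. Outside $m$ disks in the base, $X$ has a fiberwise psc metric that equals $g$ over each boundary sphere. Capping off with $m$ copies of $Z$ gives $\hat A(X)\pm m\hat A(E)=0$.

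But $\hat A$ vanishes on every bundle over a sphere whose fiber has trivial rational Pontryagin classes \cite[Proposition 1.9]{HSS}. So $\hat A(E)=0$, a contradiction.
\end{proof}

By \cite[Theorem D]{Bu}, the conclusion of the next corollary holds under its topological hypotheses whenever $M$ admits a socket metric. Theorem \ref{B} supplies that metric.

\begin{corollary}
Let $M^{4n-1}\in\Sym$, $n\ge2$, be spin, with $H^1(M;\mathbf Z/2)=0$ and vanishing Pontryagin classes. Then $\pRc(M)/\Diff(M)$ has infinitely many path components. In particular this holds for every compact simply connected Lie group of such a dimension.
\end{corollary}

\subsection{Connected sums}

A manifold has a \emph{core metric} if the complement of a disk has a pRc metric with round, strictly convex boundary. Complex and quaternionic projective spaces are examples. By \cite[Corollary 3.18]{Bu}, the existence of a socket metric is preserved under connected sum with such manifolds. Together with Theorem \ref{B}, this gives the following.

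\begin{corollary}
Let $M^d\in\Sym$ with $d\ge6$, and let $X_1^d,\dots,X_m^d$ have core metrics. Then $M\#X_1\#\cdots\#X_m$ admits a socket metric, and in particular a pRc metric. If it is spin, the conclusions of Theorem \ref{A} hold for it.
\end{corollary}

\end{document}
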